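# Thom polynomials of Morin singularities have negative coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rimányi conjectured in 2001 that the Thom polynomials of the Morin singularities $A_d$ have nonnegative coefficients in the Chern classes of the virtual normal bundle. We disprove this conjecture. In every relative codimension $\ell\ge2$, the Thom polynomial of $A_d$ has a negative coefficient for all sufficiently large $d$. The obstruction comes from the compactified Jacobian of a non-planar curve of genus 12.

## 1. Introduction

A germ $(\mathbb C^n,0)\to(\mathbb C^{n+\ell},0)$ has the Morin singularity $A_d=\Sigma^{1_d}$ if its local algebra is $\mathbb C[t]/(t^{d+1})$. For a generic map $f:M\to M'$, the class of the closure of the $A_d$-locus is a universal polynomial $\mathrm{Tp}_d^\ell$ in the classes $c_i=c_i(f^*TM'-TM)$. For example,
$$\mathrm{Tp}_3^0=c_1^3+3c_1c_2+2c_3,\qquad \mathrm{Tp}_2^1=c_2^2+c_1c_3+2c_4 .$$

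For maps of corank one these strata are well understood. In the real setting, Lippner and Szűcs [LS] used them to compute the rational cobordism ring of Morin maps. For arbitrary corank, the structure of $\mathrm{Tp}_d^\ell$ is a central problem of global singularity theory.

**Conjecture** (Rimányi [R1, Conjecture 5.5]; see also [FR, §13]). *All coefficients of $\mathrm{Tp}_d^\ell$ are nonnegative.*

The conjecture holds for $\ell=0$, $d\le8$ by Rimányi's computations [R1], and for $d\le4$ and all $\ell$ by Bérczi and Szenes [BS]. Pragacz and Weber [PW] proved the weaker property of Schur positivity for all $d$ and $\ell$. The survey [R2] reports that all known Morin Thom polynomials satisfy the conjecture; see also the recent discussion in [BF].

Every monomial of $\mathrm{Tp}_d^\ell$ has at most $d$ factors [BS]. With $c_0=1$, it can therefore be written as
$$c_{\ell+1+a_1}\cdots c_{\ell+1+a_d},\qquad \textstyle\sum a_i=0. \tag{1}$$

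**Theorem.** *There is $d_0$ such that $\mathrm{Tp}_d^\ell$ has a negative coefficient for every $d\ge d_0$ and every $\ell\ge2$. Such a coefficient occurs at a monomial (1) with all $a_i\ge-3$ and $\sum|a_i|\le28$.*

The stronger positivity conjectures of [BS] and [Be] therefore also fail for large $d$. The proof does not give an explicit $d_0$, and it leaves the cases $\ell=0,1$ open.

**Outline.** Positivity would bound the growth in $d$ of certain characteristic numbers of the divisors $(d+1)p$ on a family of pointed curves. We compute these numbers on the relative compactified Jacobian. For one family of genus 12, some fibres contain a Grassmannian of dimension 15. This produces an excess intersection number that is at least a constant times $d^{24}$ (Proposition 10). Positivity forces the same number to be $o(d^{24})$ (Proposition 7).

**Conventions.** We work over $\mathbb C$, with rational coefficients, and use intersection theory as in [Fu]. For a partition $\nu$, let $\operatorname{len}\nu$ be its number of parts and put $\operatorname{wt}\nu=|\nu|+\operatorname{len}\nu$. Write $m_\nu$ for the monomial symmetric function, applied to Chern roots. Call $\nu$ *admissible* if $|\nu|\le14$ and all its parts are at most 3.

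We shall refute the following hypothesis.

**(P)** For infinitely many $d$ there is an $\ell\ge2$ for which all the monomials specified in the Theorem have nonnegative coefficients.

Estimates that use (P) are taken along this set of $d$. Throughout, $N=d+1$.

## 2. A consequence of positivity

We use the Hilbert scheme description of Thom polynomials, as in [BS, FR]. Let $\mathrm{Cur}_d\subset\mathrm{Hilb}^N(\mathbb C^n)$ be the closure of the set of curvilinear schemes supported at $0$. It carries the rank $d$ bundle $\mathcal N=\mathfrak m/I_Z$. Let $J(n,m)$ be the space of jets, of high order, of maps $(\mathbb C^n,0)\to(\mathbb C^m,0)$. Put
$$I(n,m)=\{(Z,F)\in \mathrm{Cur}_d\times J(n,m):F|_Z=0\}.$$
This is a vector bundle over $\mathrm{Cur}_d$, cut out by a regular section of $\mathcal N\otimes\mathbb C^m$. For $m\ge n$ it maps birationally onto the closure of the $A_d$-locus. For $m=n-1$ the projection $\rho:I(n,n-1)\to J(n,n-1)$ is birational, since a smooth curve germ has just one subscheme of length $N$.

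**Lemma 1.** *The equivariant class $\rho_*m_\nu(\mathcal N)$ is a polynomial $M_{d,\nu}$ of degree $|\nu|$ in the classes $c_i(\mathbb C^{n-1}-\mathbb C^n)$. If (P) holds and $\nu$ is admissible, its coefficients lie between $0$ and $m_\nu(1,2,\dots,d)$.*

*Proof.* Add to the target a summand of rank $\ell+1$ with Chern classes $b_i$, where $b_0=1$. Expanding the Euler class of its tensor product with $\mathcal N$ gives
$$\mathrm{Tp}_d^\ell\big(c\cdot(1+b_1+\dots+b_{\ell+1})\big)=\sum_{\nu}\rho_*m_\nu(\mathcal N)\prod_{i=1}^d b_{\ell+1-\nu_i}.$$
This defines $M_{d,\nu}$ independently of $n$. A monomial (1) contributes to it with nonnegative multiplicities, and only if $a_i\ge-\nu_i$ for some ordering of the $a_i$. So under (P) its coefficients are nonnegative.

For $n=1$, let $u$ be the cotangent class. Then $c_i=u^i$, and $\mathcal N$ has roots $u,2u,\dots,du$. Hence the coefficients sum to $m_\nu(1,\dots,d)$. ∎

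## 3. A family of curves of genus 12

Give $x,y,z,w$ the weights $8,9,10,12$, and put $q_1=y^2-xz$ and $q_2=z^2-xw$. Let $V\cong\mathbb C^{21}$ parametrize the maps
$$F=(q_1+L_1,\ q_2+L_2,\ Q-x^3+L_3). \tag{2}$$
Here the $L_i$ are linear forms, and $Q$ is a quadratic form in which $w^2$ has coefficient 1. Let $\Sigma\subset V$ be the subspace $L_1=L_2=L_3=0$, of codimension 12.

The terms of highest weight are $(q_1,q_2,w^2-x^3)$. They define the monomial curve of the semigroup $\langle8,9,10,12\rangle$, which has 12 gaps. Homogenizing with a variable of weight 1 therefore gives a flat family of integral projective curves of arithmetic genus 12. They are local complete intersections (lci). Each has one point $\infty$ at infinity, which is smooth, and a marked point $p$ at the origin.

**Lemma 2.** *Let $C$ be one of these curves. A point of embedding dimension 4 is necessarily the only singular point of $C$. If there is no such point, the compactified Jacobian of $C$ has dimension 12.*

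*Proof.* A general weighted homogeneous complete intersection curve with weights $\alpha_i$ and degrees $\beta_j$ has Milnor number $1+(\sum\beta_j-\sum\alpha_i)\prod\beta_j/\prod\alpha_i$. This gives the following $\delta$-invariants.

| weights | degrees | branches | $\delta$ |
|---|---|---|---|
| $1,1,1,1$ | $2,2,2$ | 8 | 12 |
| $1,1,1$ | $3,3$ | 9 | 18 |
| $1,1,2$ | $4,4$ | 8 | 20 |
| $1,2,3$ | $6,6$ | 6 | 21 |

By semicontinuity, these are lower bounds for $\delta$ whenever the equations have at least these weighted orders. The first row proves the first assertion.

Next, a germ $\{f=g=0\}\subset\mathbb C^3$ with $\delta\le12$ lies on a smooth or ADE surface. Suppose not, and apply the recognition criteria for simple singularities [AGV] to the general member $f+\lambda g$. The quadratic parts have rank at most 1. If they all vanish, we are in the second row. Otherwise we may assume $f\equiv z^2$ and $g\equiv0$ modulo $\mathfrak m^3$.

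Excluding type $D$, the cubic parts restricted to $z=0$ are all cubes. So either they all vanish, giving the third row, or they span $y^3$. In the latter case let $b,c$ be the coefficients of $x^2z,x^4$. Excluding $E_6$ gives $b^2=4c$. Both are affine in $\lambda$, so both are constant, and the substitution $z\mapsto z-bx^2/2$ removes them. Excluding $E_7$ and $E_8$ then removes $x^3y$ and $x^5$, giving the fourth row. Each case contradicts $\delta\le12$.

So every germ of $C$ of embedding dimension at most 3 lies on some $\mathbb C^2/G$ with $G\subset SL_2$ finite. Let $\widetilde C\subset\mathbb C^2$ be its preimage, a reduced curve. The map $I\mapsto I\mathcal O_{\mathbb C^2}$ is injective on ideals of colength $n$ at the origin, since taking invariants recovers $I$. It lands in finitely many components of $\mathrm{Hilb}(\mathbb C^2)^G$. These are symplectic, of dimension $2n-v^t\mathsf Cv\le2n$, where $v$ is the dimension vector and $\mathsf C$ is the affine Cartan matrix [Na].

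Reduced subschemes are dense in $\mathrm{Hilb}(\widetilde C)$ [BGS]. Hence $\mathrm{Hilb}(\widetilde C)$ is isotropic, and so are all its subvarieties. Its intersection with the components above thus has dimension at most $n$. It follows that $\dim\mathrm{Hilb}^n(C)\le n$. For large $n$ this scheme is a $\mathbb P^{n-12}$-bundle over the compactified Jacobian [AK]. ∎

The equations $q_1=q_2=0$ define the quartic $(1:s:s^2:s^4)$ in $\mathbb P^3$. It has a cusp at $(0:0:0:1)$, where $Q\ne0$. Put
$$\phi(s)=Q(1,s,s^2,s^4).$$
This is an arbitrary monic polynomial of degree 8 with no $s^7$ term. Call a point of $\Sigma$ *special* if $\deg\gcd(\phi,\phi')\ge2$. The special points have codimension 14 in $V$.

**Lemma 3.** *The map from $\Sigma$ to triples of quadrics is transverse to all $GL_4\times GL_3$-orbits. At a non-special point of $\Sigma$, the family (2) is a versal deformation of the pointed germ $(C,p)$. If $\phi$ has simple roots, this germ is isomorphic to the cone $q_1=q_2=Q=0$, and perturbations of degree at most 2 are versal for the cone.*

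*Proof.* The stabilizer in $GL_4$ of the pencil $\langle q_1,q_2\rangle$ consists of scalars and rescalings of $s$. So the $GL_4\times GL_2$-orbit of $(q_1,q_2)$ has dimension $14+4=18$, in a space of dimension 20. Its tangent space maps to zero in the deformation space $\langle1,z\rangle$ of the cusp $y^2=z^3$. The perturbations $(Q,0)$ and $(0,Q)$ map to a basis of that space. Since the third quadric varies freely up to scale, the first assertion follows.

Let $\mathcal O=\mathbb C\{x,y,z,w\}$, and let $T=\mathfrak m\langle\partial F\rangle+(F)\mathcal O^3$ be the contact tangent space. We have just dealt with degree 2, and the $L_i$ supply degree 1. By Nakayama's lemma it remains to show that $\mathfrak m^3\mathcal O^3\subset T+\mathfrak m^4\mathcal O^3$.

The graded ring $S=\mathbb C[x,y,z,w]/(q_1,q_2,Q)$ has Hilbert function $1,4,7,8,8,\dots$. Setting $x=1$ identifies $S_3$ with $R=\mathbb C[s]/(\phi)$. It identifies $S_2$ with the kernel of the residue functional, which is the coefficient of $s^7$.

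The Jacobian matrix of $(q_1,q_2,Q)$ gives a map $R^4\to R^3$. It kills $R\cdot(1,s,s^2,s^4)$. Its cokernel is $R/(\phi')$, generated by the third basis vector. The residue pairing is nondegenerate and $1,s,s^2,s^4$ are independent, so
$$S_2^4+R\cdot(1,s,s^2,s^4)=R^4.$$
Hence $S_2^4\to S_3^3$ also has cokernel $R/(\phi')$.

If $\phi$ has simple roots, this cokernel vanishes, so the cone is 2-determined and the last assertion follows. At any non-special point the cokernel is spanned by $(0,0,x^3)$. This vector lies in $T$, because it equals $2F$ minus the Euler derivative of $F$. ∎

**The base.** All coordinates of $V$ have positive weight, so $V$ determines a sum $E$ of positive line bundles on $\mathbb P^{14}$. The total space of $E$ carries the family (2), twisted accordingly. We also write $\Sigma$ for the corresponding subbundle. Let $B\cong\mathbb P^{14}$ be a very general section of $E$, and let $H$ be the hyperplane class. Then $B$ contains only finitely many special points.

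Embed the curves over $E$ by a high multiple of $\infty$. In the relative Hilbert scheme, consider triples $(C,\infty,p)$ with $C$ integral and lci, $H^1(\mathcal O_C(1))=0$, $\infty$ smooth and $p\ne\infty$. Let $U$ be the component containing $E$.

Deformations of lci curves are unobstructed, and local deformations of their singularities globalize. So $U$ is smooth and quasi-projective. Its family $h:\mathcal C\to U$ is versal at all singularities, and also for the pointed germs at $p$. We have $B\subset E\subset U$.

Let $\rho:X_d\to U$ be the closure, in $\mathrm{Hilb}^N(\mathcal C/U)$, of the divisors $Np$ on smooth curves. By versality it is locally a smooth pullback of $I(n,n-1)\to J(n,n-1)$. Thus Lemma 1 applies to $X_d$, with classes $c_i$ on $U$ that do not depend on $d$.

## 4. The compactified Jacobian

The relative compactified Jacobian of degree 0 is projective over $U$ and has a universal sheaf $\mathcal F$ [AK]. We trivialize $\mathcal F$ along $\infty$. Let $\pi:P\to U$ be the closure of the Jacobians of the smooth curves, and put
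$$K=-Rh_*\mathcal F(\infty),$$
a virtual bundle of rank 10 on $P$. An *admissible class* is a linear combination of the classes
$$\Phi_\nu=H^{14-|\nu|}m_\nu(K),\qquad \nu\text{ admissible}.$$
We pull classes back to $X_d$ along the morphism $Z\mapsto I_Z(N\infty)$.

**Lemma 4.** *Under (P), $\int_{X_d}[B]\,\Phi_\nu=O(d^{\operatorname{wt}\nu})$ for admissible $\nu$.*

*Proof.* Let $\psi$ be the cotangent line at $\infty$. On $X_d$ we have $\mathcal F=I_Z(N\infty)\otimes\psi^N$, and so
$$K=\psi^N\otimes\Big(\mathcal N+R^1h_*\mathcal O-\sum_{j=1}^{N+1}\psi^{-j}\Big).$$
Now $m_\nu(K)$ is the coefficient of $\prod y_{\nu_i}$ in the multiplicative class of $K$ with series $1+y_1z+y_2z^2+y_3z^3$. It is therefore a sum of $O(d^{\operatorname{len}\nu})$ products of $|\nu|$ Chern roots, with bounded coefficients.

Expand it in $c_1(\psi)$, the roots of $R^1h_*\mathcal O$, and the roots $z_i$ of $\mathcal N$. Each $z_i$ has exponent at most 3. Replace all coefficients by their absolute values, put $z_i=i$, and put the other variables equal to 1. The result is $O(d^{\operatorname{wt}\nu})$. By Lemma 1, it bounds the integral up to a constant factor. ∎

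**Lemma 5.** *If $|\nu|\le14$ and $\operatorname{wt}\nu\le23$, then $\pi_*m_\nu(K)=0$ in $H^*(U)$.*

*Proof.* This class has complex degree at most 2. By versality, curves with a non-planar singularity have codimension at least 5. So we may restrict to the locally planar curves. There $P$ is the whole compactified Jacobian, and it is smooth by versality [FGS].

We use the following result of Maulik, Shen and Yin [MSY, Theorems 0.1 and 0.2]. Consider a family of integral locally planar curves of genus $g$ over a smooth base, with a section through the smooth locus and with smooth relative compactified Jacobian. Then:

- The perverse filtration $\mathsf P_\bullet$ on the cohomology of the compactified Jacobian is multiplicative.
- The component $\mathfrak F_j:H^{2i}\to H^{2(i+j-g)}$ of the Fourier transform defined by Arinkin's Poincaré sheaf takes values in $\mathsf P_j$.

The Poincaré sheaf restricts to $\mathcal F$ along the Abel–Jacobi embedding $a$ of the curve [Ar]. So $-K$ is the Fourier–Mukai transform of $a_*\mathcal O(\infty)$, a sheaf supported in codimension $g-1$. By Riemann–Roch, $\mathrm{ch}(K)=\mathfrak F(\gamma)$ for a class $\gamma$ whose components have complex degree at least $g-1$. Hence $\mathrm{ch}_k(K)\in\mathsf P_{k+1}$.

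The function $m_\nu$ is a combination of products of at most $\operatorname{len}\nu$ power sums. Therefore $m_\nu(K)\in\mathsf P_{\operatorname{wt}\nu}\subset\mathsf P_{23}$. The map $\pi_*$ is induced by the trace $R\pi_*\mathbb Q\to\mathbb Q[-24]$, so it kills $\mathsf P_{23}$. ∎

## 5. High multiples of a section

The next lemma says that a high multiple of a section behaves numerically like a union of fibres. It is in the spirit of a theorem of Fulger and Lehmann on movable classes [FL, Theorem 6.11]. Subscripts 1 and 2 on $A$ and $\alpha$ denote pullbacks from the two factors.

**Lemma 6.** *Let $\pi:\bar P\to\bar U$ be a morphism of projective varieties whose generic fibre is an abelian variety $J$ of dimension $g$. Let $s$ be a rational point of $J$. Let $X^N\subset\bar P$ be the closure of $Ns$, and let $Y^N\subset\bar P\times\bar P$ be the closure of $\{(Ns(\pi x),x)\}$. Let $A$ be ample on $\bar P$, and let $\alpha$ be a polynomial of degree $\dim\bar U$ in Chern classes of vector bundles on $\bar P$. Then*
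$$\int_{Y^N}A_1^g\,\alpha_2=(A^g\cdot J)\int_{X^N}\alpha+o(N^{2g}).$$

*Proof.* Let $Z$ be the blow-up of the diagonal in the main component of $\bar P\times_{\bar U}\bar P$, with exceptional divisor $D_0$. View $Z$ over the second factor. Its general fibre is an abelian variety blown up at a point. The strict transform $\widehat Y^N$ is the closure of a rational section.

We claim that there are numbers $n_N$ such that, for all Cartier divisors $D_1,\dots,D_g$ on $Z$,
$$\int_{\widehat Y^N}D_1\cdots D_g\,\alpha_2=n_N\,(D_1\cdots D_g)_{\rm fibre}+o(N^{2g}). \tag{3}$$
This proves the lemma. Indeed, $Y^N$ meets the diagonal along $X^N$, generically transversally. So $(-1)^{g-1}D_0^g\cap[\widehat Y^N]$ pushes forward to $[X^N]$. Since $(-1)^{g-1}D_0^g$ has fibre degree 1, we apply (3) to this product and to $A_1^g$.

To prove (3), we may assume by linearity that $\alpha$ is a product of Chern classes of globally generated bundles. Represent it by a very general degeneracy locus, of dimension $g$. By Kleiman transversality we may restrict to one component $S$ of this locus, replacing $\widehat Y^N$ by the closure $S_N$ of the section over $S$.

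Let $L$ be ample on $S$ and $M$ ample on $Z$. Over the function field of a very general curve in $S$, the height of $Ns$ is $O(N^2)$ by the Néron–Tate theorem. Subtracting a multiple of $D_0$ only lowers degrees, so $ML^{g-1}\cdot S_N=O(N^2)$. The sequence $M^jL^{g-j}\cdot S_N$ is log-concave by the Khovanskii–Teissier inequalities, and its first term is constant. Hence
$$M^jL^{g-j}\cdot S_N=O(N^{2j}). \tag{4}$$

By multilinearity we may take the $D_i$ sufficiently ample. It then suffices to show that replacing one divisor by another changes the ratio of integral to fibre degree by $o(N^{2g})$. Equivalently, we must show
$$D_1\cdots D_{g-1}D\cdot S_N=o(N^{2g})\quad\text{whenever}\quad (D_1\cdots D_{g-1}D)_{\rm fibre}=0.$$

Intersect very general members of $|D_1|,\dots,|D_{g-1}|$. Over a dense open set $S^\circ\subset S$, we obtain a family of irreducible curves on which $D$ has degree 0. By Bertini's theorem, every component of the curve $\Gamma_N$ cut out on $S_N$ meets the part over $S^\circ$.

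For rational $\epsilon>0$, the divisors $\pm D+\epsilon M$ are relatively ample on this family. So for a constant $C_\epsilon$, multiples of $\pm D+\epsilon M+C_\epsilon L$ on its closure have no base points over $S^\circ$. By (4),
$$|D\cdot\Gamma_N|\le\epsilon\,M\cdot\Gamma_N+C_\epsilon L\cdot\Gamma_N\le\epsilon\,O(N^{2g})+C_\epsilon O(N^{2g-2}).$$
As $\epsilon$ is arbitrary, the claim follows. ∎

## 6. The excess class and its upper bound

Fix a very ample class $A$ on a projective closure of $P$. Let $Y_d$ be the component of $X_d\times_UP$ that dominates $U$. Let $\mathfrak C$ be the normal cone of $X_d\times_UP$ in $X_d\times P$. It lies in the pullback of $T_U$. Write
$$[\mathfrak C]=[T_U|_{Y_d}]+[\mathfrak C^{\rm ex}],\qquad \Xi_d=0^![\mathfrak C^{\rm ex}].$$
Intersection with the diagonal $\Delta$ of $U$ then gives
$$\Delta^![X_d\times P]=[Y_d]+\Xi_d. \tag{5}$$
For an admissible class $\Phi$, define the *excess number*
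$$e_d(\Phi)=\int_{\Xi_d}[B]\,A_1^{12}\,\mathrm{pr}_2^*\Phi.$$

**Proposition 7.** *Under (P), $e_d(\Phi)=o(d^{24})$ for every admissible $\Phi$.*

*Proof.* **Step 1: $\operatorname{wt}\nu\le23$.** Pair (5) with $[B]A_1^{12}\mathrm{pr}_2^*\Phi_\nu$. The left side gives $\int_B\rho_*(A^{12})\,\pi_*\Phi_\nu$, which vanishes by Lemma 5.

Compactify $U$ smoothly, and compactify $P$ so that $\pi$ and the bundles involved extend. Since $B$ is complete, this does not affect our integrals. On the smooth compactification, $[B]$ is a rational polynomial in Chern classes. Apply Lemma 6 with $s=\mathcal O(\infty-p)$. Together with Lemma 4, it shows that the integral over $Y_d$ is $o(d^{24})$. Hence $e_d(\Phi_\nu)=o(d^{24})$.

**Step 2: the support of $\Xi_d$.** Where $p$ is a smooth point, $X_d\to U$ is an isomorphism, so $\mathfrak C^{\rm ex}$ is empty there.

It is also empty where $\pi$ has local fibre dimension 12. Indeed, the support of every component of $\mathfrak C$ has dimension at least $\dim U+12$. On this locus, $Y_d$ is the only subvariety of the fibre product that large.

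By Lemma 2, the part of $\mathfrak C^{\rm ex}$ over $B$ therefore lies over $B\cap\Sigma$. Its image in $P$ lies in the closed set $W\subset P|_{B\cap\Sigma}$ where the local fibre dimension is at least 13.

**Step 3: $\operatorname{len}\nu\ge11$.** On a Gorenstein curve, the sheaves with $h^0(\mathcal F(k\infty))>0$ are the sheaves $I_D^\vee(-k\infty)$ with $D\in\mathrm{Hilb}^k(C)$. They form a degeneracy locus of expected codimension $12-k$. So if this locus meets a subvariety of dimension at least 13, every component of the intersection has dimension at least $k+1$.

For $k=1$ this is impossible, as $\mathrm{Hilb}^1(C)=C$. Hence $K|_W=R^1h_*\mathcal F(\infty)$ is a vector bundle of rank 10. Thus $e_d(\Phi_\nu)=0$ when $\operatorname{len}\nu\ge11$.

**Step 4: $|\nu|=14$ and $\operatorname{len}\nu=10$.** This is the only remaining case. Write $\nu=(1^{10})+\mu$, where $|\mu|=4$ and the parts of $\mu$ are at most 2.

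On $W$, the connecting map $\psi^{-2}\to K$ vanishes exactly where $h^0(\mathcal F(2\infty))>0$. Now $\mathrm{Hilb}^2(C)$ is the union of a surface and $\mathbb P(T_pC)=\mathbb P^3$. By the dimension estimate of Step 3 with $k=2$, the zero locus lies in the image of this $\mathbb P^3$-bundle.

On that bundle, $K$ is minus a line bundle of fibre degree $\pm1$, plus classes from $B$. The projective bundle relation therefore gives $m_\mu(K)=\sum_{j\le3}a_jH^{4-j}c_j(K)$ there, with constants $a_j$. It follows that $e_d$ kills
$$c_{10}(K\otimes\psi^2)\Big(m_\mu(K)-\sum_{j\le3}a_jH^{4-j}c_j(K)\Big).$$
On $B$, the class $c_1(\psi)$ is a multiple of $H$. Expanded in the ten roots of $K$, the displayed class is thus $\Phi_\nu$ plus a combination of admissible $\Phi_{\nu'}$ with $|\nu'|\le13$ and $\operatorname{len}\nu'\le10$. Step 1 applies to these. ∎

## 7. A distinguished curve in the family

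Let $\mathcal M\cong\mathbb C^{42}$ be the space of maps $q+L:\mathbb C^4\to\mathbb C^3$ with $q$ quadratic and $L$ linear. Let $\Omega\subset\{L=0\}$ be the closure of the set where the net spanned by $q$ contains two non-proportional reducible quadrics. A general such net contains finitely many reducible quadrics. Choosing the two quadrics, the net and a basis shows that $\Omega$ is irreducible of dimension $6+6+7+9=28$. So it has codimension 14 in $\mathcal M$.

Such nets occur in $\Sigma$. Choose distinct roots $s_i$ of $\phi$ with
$$s_1+s_2=-(s_3+s_4)=s_5+s_6=-(s_7+s_8).$$
Then $\phi$ factors in two ways into quartics without an $s^3$ term, and such quartics are restrictions of linear forms.

By Lemma 3, the preimage of $\Omega$ in $V$ has codimension 14, and its general point gives a general net of $\Omega$. It is a cone for positive weights, so $B$ meets it transversally at general points. Fix such a point $o\in B$.

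The curve $C_o$ is rational, and its singularity is a cone over eight distinct points. By Lemma 3, the family of germs at $p$ identifies a neighbourhood of $o$ in $B$ with a transversal slice to $\Omega$ in $\mathcal M$.

Large Grassmannians in compactified Jacobians of non-planar curves go back to [AIK]. We need one that lies in $P$.

**Lemma 8.** *The fibre $P_o$ contains $\mathrm{Gr}(5,8)$, and $c_5(K)^2c_4(K)$ is nonzero on it.*

*Proof.* Let $\widetilde{\mathcal O}$ be the normalization of the local ring of the cone, and let $t$ generate its radical. Then $\mathfrak m^3=t^3\widetilde{\mathcal O}$. Every 5-dimensional subspace $\Lambda\subset t^2\widetilde{\mathcal O}/t^3\widetilde{\mathcal O}=\mathbb C^8$ defines a fractional ideal $I_\Lambda$ on $C_o$, trivial away from $p$.

Suppose first that $\Lambda\subset\mathfrak m^2/\mathfrak m^3$. Then $I_\Lambda$ is an ideal of colength 7. Every scheme of length 7 is smoothable [CEVV]. Along a smoothing, the three equations of the curve lift to equations vanishing on the seven points, and general lifts define smooth curves. By versality, $I_\Lambda(7\infty)\in P$.

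The hyperplane $\mathfrak m^2/\mathfrak m^3$ has the residue equation $\sum a_i/\phi'(s_i)=0$, whose coefficients are all nonzero. So a general $\Lambda$ can be moved into it by $(\mathbb C^*)^8$. This torus acts by twisting with line bundles of degree 0.

The variety $P$ is closed, and it is stable under such twists and under duality. It therefore contains $I_\Lambda^\vee(-7\infty)$ for every $\Lambda$. On this family $K$ is $\Lambda^\vee$ plus a trivial bundle. The class $c_5(\Lambda^\vee)^2c_4(\Lambda^\vee)$ is that of a line in $\mathrm{Gr}(5,6)\subset\mathrm{Gr}(5,8)$. ∎

Let $X_B$ be the closure of the part of $X_d$ over the smooth curves of $B$. Cut it with twelve general members of $|A|$, and push forward to $B$. This gives an effective 2-cycle $\mathcal L_d$.

**Lemma 9.** *There is $c>0$ such that $\operatorname{mult}_o\mathcal L_d\ge c\,d^{24}$ for all large $d$.*

*Proof.* **Step 1: a nodal curve with the given quadratic part.** In suitable coordinates, indexed modulo 4, the net at $o$ is
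$$\Big\langle x_1x_3,\ x_2x_4,\ Q'=\sum x_i^2+\sum\kappa_ix_ix_{i+1}\Big\rangle$$
with general $\kappa_i$. Choose $\theta_i$ with $\theta_{i+4}=-\theta_i$ and $\kappa_i=2\cosh(\theta_i-\theta_{i+1})$. Consider the affine curve
$$x_1x_3=x_2x_4=Q'+2\sum_{i=1}^4x_i\cosh\theta_i+1=0.$$
On the coordinate plane $(x_i,x_{i+1})$, the last equation factors as $\prod_\pm(1+e^{\pm\theta_i}x_i+e^{\pm\theta_{i+1}}x_{i+1})$. So the curve consists of eight lines $l_i$, $i\in\mathbb Z/8$. The line $l_i$ meets $l_{i\pm1}$ and $l_{i+4}$, giving twelve nodes.

Move the origin to a general point of $l_1$, obtaining a point of $\mathcal M$. The projective closure of the curve is a canonically embedded stable curve of genus 5. Every small deformation of it is again an intersection of three quadrics. So the smoothing parameters $u_e$ of the twelve nodes are independent.

The locus $u=0$ thus has dimension 30. It is parametrized by the quadratic part $\omega\in\Omega$, the position $\zeta$ of the origin on $l_1$, and the scale of $L$. Fix the scale by normalizing one coefficient of $L$. Nearby maps are then $q(\omega,\zeta,u)+L(\omega,\zeta,u)$, with $q(\omega,\zeta,0)=\omega$.

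**Step 2: a chart over the blow-up of $o$.** Put $u_e=tv_e$ and consider
$$q(\omega,\zeta,tv)+t\,L(\omega,\zeta,tv)\in\mathcal M.$$
At $t=0$ this equals $\omega$. By the implicit function theorem, we can solve for $\omega=\omega(t,\zeta,v)$ so that it lies in the slice $B$. This defines a map $\varphi$ from a 14-dimensional polydisc to $B$. It is injective on $t\ne0$, and $\varphi^*\mathfrak m_o=(t)$.

Hence $\varphi$ lifts to the blow-up of $B$ at $o$. The lift is nonconstant on the axis $t=v=0$. Otherwise, translating the origin along $l_1$ would only rescale the linear part, which would then vanish at some point of a nodal curve.

Pull back the family by $\varphi$ and blow up $p$ over $t=0$. The central fibre becomes the union of the eight lines and the normalization of $C_o$. Its dual graph $\Gamma$ has vertices $1,\dots,8,\infty$. It has twelve inner edges, with parameters $u_e$. It also has eight outer edges $i\to\infty$, whose parameters equal $t$ up to units. The point $p$ lies on component 1.

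**Step 3: the equations of $\mathcal L_d$.** All components of the central fibre are rational. We use the standard description of periods near such a curve [Fa, Ch. III]. The Jacobian of a nearby smooth curve is a quotient of $\mathrm{Hom}(H_1(\Gamma,\mathbb Z),\mathbb C^*)$ by a lattice. The lifts of $\mathcal O(N(\infty-p))$ to this torus are indexed by the integer flows $f$ of total value $N$ from $1$ to $\infty$. Up to a global sign convention, the lift indexed by $f$ is
$$\gamma\mapsto(\text{holomorphic unit})\cdot\prod_{\text{edges }e}(\text{parameter of }e)^{f_e\gamma_e}.$$
A family of line bundles of multidegree zero has a lift given by units.

Our twelve general hyperplanes meet $\mathrm{Pic}^0(C_o)$ transversally at some point. So their intersection contains a local section $\eta$ of $\mathrm{Pic}^0$ near $o$. The cycle $\mathcal L_d$ contains the locus $\mathcal O(N(\infty-p))\cong\eta$, and $\eta$ has multidegree zero on our nodal model.

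Orient each inner edge as $e=(i\to j)$ with $i<j$. The twelve integers $f_e$ are arbitrary, and they determine the flows $r_i$ on the outer edges. The triangles $\infty\to i\to j\to\infty$ form a basis of $H_1(\Gamma,\mathbb Z)$. The branch of our locus indexed by $f$ is therefore given by $u_e^{f_e}t^{r_j-r_i}=\text{unit}$, that is,
$$v_e^{f_e}=t^{\,r_i-r_j-f_e}\cdot(\text{unit})\qquad\text{for all inner }e=(i\to j). \tag{6}$$

**Step 4: counting.** Suppose that
$$0<f_e<r_i-r_j\qquad\text{for all inner }e=(i\to j). \tag{7}$$
Then (6) defines a surface germ that meets $t=0$ along the $\zeta$-axis with multiplicity $\prod f_e$. Different flows give branches that are disjoint on $t\ne0$.

The multiplicity of $\mathcal L_d$ at $o$ is the degree of the intersection of its strict transform with the exceptional divisor. By Step 2, it is therefore at least $\sum_f\prod_ef_e$, summed over the flows satisfying (7).

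Condition (7) defines an open subset of $\mathbb R^{12}$ in the variables $f_e/N$, independent of $N$. This subset is nonempty. For small $\epsilon$, take $f_{i\to i+1}=N\epsilon^i$ for $1\le i\le7$, and $f_e=N\epsilon^8$ on the other inner edges. Then $r_i\sim N\epsilon^{i-1}$, and (7) holds.

A small ball in this subset contains at least a constant times $N^{12}$ integer flows. For each of them, $\prod f_e$ is at least a constant times $N^{12}$. ∎

## 8. The lower bound

**Proposition 10.** *There are an admissible class $\Phi^*$ and $c>0$ such that $e_d(\Phi^*)\ge c\,d^{24}$ for all large $d$.*

*Proof.* Fix a large $n$ and let $\mathcal V=h_*\mathcal F(n\infty)$ on $P$. The bundle of lines $\mathbb P(\mathcal V)$ is the closure, in $\mathrm{Hilb}^n(\mathcal C/U)$, of the divisors on smooth curves.

**Step 1: restricting the cone to $B$.** Consider a non-special point of $B\cap\Sigma$. By Lemmas 2 and 3, $p$ is the only singular point of its curve, and both $U$ and $E$ are versal at $p$. So $U$ is locally an analytic product $E\times\mathbb C^a$, with the family near $p$ constant along $\mathbb C^a$. Hilbert schemes depend only on the germs of the family along the supports. Hence $X_d$ and $\mathbb P(\mathcal V)$ are locally products as well, and so are the pullbacks of $Y_d$ and $\mathfrak C$ to $\mathbb P(\mathcal V)$.

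The sections of $E$ generate its 1-jets, and $B$ is very general. Near the non-special points, Bertini's theorem therefore gives the following for all $d$.

(a) $X_d$, $P$ and $Y_d$ meet $B$ properly. The intersections $X_B,P_B,Y_B$ have dimensions $14,26,26$, and have no component lying over singular curves.

(b) $\mathfrak C$ meets $T_B\subset T_U$ properly, in dimension 40. Here Bertini's theorem applies off the zero section, and the part in the zero section has smaller dimension by (a).

Proper intersections commute as cycles. So near these points, $\mathfrak C\cdot T_B$ is the specialization of $X_B\times P_B$ to the normal cone of the diagonal of $B$.

Let $\iota:T_B\to T_U$ be the inclusion. By (b), every distinguished variety of $\iota^![\mathfrak C^{\rm ex}]$ is either a proper component or lies over one of the finitely many special points. Over a single point of $B$, the normal bundle of $\iota$ is trivial. So the contributions of the second kind are effective [Fu, Theorem 12.1]. Thus $\iota^![\mathfrak C^{\rm ex}]$ is represented by an effective cycle $\mathfrak C'$ that equals the proper intersection near $o$. By functoriality,
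$$[B]\cdot\Xi_d=0^!_{T_B}\mathfrak C'. \tag{8}$$

**Step 2: the class $\Phi^*$.** On $\mathbb P(\mathcal V)$, evaluation at $\infty$ vanishes on the divisors that contain $\infty$. So, up to a line bundle from the base, $\mathcal O(1)$ is the norm of the relatively ample bundle $\mathcal O(\infty)$. Norms of globally generated line bundles are globally generated. Hence over $B$, the class $\xi=c_1(\mathcal O(1))+kH$ is semiample for large $k$.

Let $r$ be the fibre dimension of $\mathbb P(\mathcal V)$ over $P$. Then $\xi^{r+j}$ pushes forward to $c_j(K)$ plus a combination of the classes $H^{j-i}c_i(K)$ with $i<j$. On the triple fibre product of $\mathbb P(\mathcal V)$ over $P$, take
$$\xi_1^{r+5}\xi_2^{r+5}\xi_3^{r+4},$$
and replace $\xi$ by a fixed base-point-free multiple. Let $\Phi^*$ be the push-forward of this product. It is admissible, because a product of three elementary symmetric functions involves only those $m_\nu$ with parts at most 3.

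Cut the triple fibre product over $P_B$ with general divisors representing this product, and push forward to $B$. This gives an effective 12-cycle $\mathcal P$. We claim that $\operatorname{mult}_o\mathcal P\ge1$.

By Lemma 8, the intersection meets the fibre over $o$. It remains to see that none of its components is contracted. On a smooth Jacobian $c(K)=e^\Theta$, so $c_5(K)^2c_2(K)>0$. Thus general divisors through a general point of a general fibre already cut out that point as an isolated point of the fibre, even with two divisors omitted. The incidence variety of points and divisors is irreducible. So every component of a general intersection contains such a point, which proves the claim.

**Step 3: the multiplicity estimate.** Pull $\mathfrak C'$ back to the triple fibre product. Cut it with the general divisors defining $\mathcal L_d$ and $\mathcal P$, and push forward to $T_B$. We obtain an effective 14-cycle $G$. By (8),
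$$e_d(\Phi^*)=\deg 0^!G.$$

By (a), the same cuts on the main component $T_B|_{Y_B}$ avoid the fibre over $o$. Specialization commutes with proper intersections and with proper push-forward. So near that fibre, $G$ is the specialization of $\mathcal L_d\times\mathcal P$ to the normal cone of the diagonal of $B$. Multiplicity cannot decrease under specialization. By Lemma 9,
$$\operatorname{mult}_{(o,0)}G\ \ge\ \operatorname{mult}_o\mathcal L_d\cdot\operatorname{mult}_o\mathcal P\ \ge\ c\,d^{24}.$$

We finish as in [Fu, §12.4]. The vector fields on $B=\mathbb P^{14}$ that vanish at $o$ generate $T_B$ away from $o$. The graph of a general one therefore meets $G$ in finitely many points, one of which is $(o,0)$. All local intersection numbers are positive, and the one at $(o,0)$ is at least the multiplicity of $G$ there. Hence $\deg0^!G\ge c\,d^{24}$. ∎

**Proof of the Theorem.** Under (P), Propositions 7 and 10 contradict each other. So (P) is false, which is the statement of the Theorem. ∎

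## References

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps I*, Birkhäuser, 1985.

[AIK] A. Altman, A. Iarrobino, S. Kleiman, Irreducibility of the compactified Jacobian, in *Real and Complex Singularities* (Oslo, 1976).

[AK] A. Altman, S. Kleiman, Compactifying the Picard scheme, *Adv. Math.* 35 (1980); II, *Amer. J. Math.* 101 (1979).

[Ar] D. Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, *J. Algebraic Geom.* 22 (2013).

[Be] G. Bérczi, Thom polynomials of Morin singularities and the Green–Griffiths–Lang conjecture, arXiv:1011.4710.

[BF] G. Bérczi, L. Fehér, Positivity in classical enumerative geometry: a case study in synchronized AI-assisted mathematics, arXiv:2605.25271.

[BGS] J. Briançon, M. Granger, J.-P. Speder, Sur le schéma de Hilbert d'une courbe plane, *Ann. Sci. ÉNS* 14 (1981).

[BS] G. Bérczi, A. Szenes, Thom polynomials of Morin singularities, *Ann. of Math.* 175 (2012).

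[CEVV] D. Cartwright, D. Erman, M. Velasco, B. Viray, Hilbert schemes of 8 points, *Algebra Number Theory* 3 (2009).

[Fa] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352, 1973.

[FGS] B. Fantechi, L. Göttsche, D. van Straten, Euler number of the compactified Jacobian and multiplicity of rational curves, *J. Algebraic Geom.* 8 (1999).

[FL] M. Fulger, B. Lehmann, Morphisms and faces of pseudo-effective cones, arXiv:1601.03314.

[FR] L. Fehér, R. Rimányi, Thom series of contact singularities, *Ann. of Math.* 176 (2012); arXiv:0809.2925.

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[LS] G. Lippner, A. Szűcs, Multiplicative properties of Morin maps, arXiv:0710.2681.

[MSY] D. Maulik, J. Shen, Q. Yin, Perverse filtrations and Fourier transforms, arXiv:2308.13160.

[Na] H. Nakajima, *Lectures on Hilbert Schemes of Points on Surfaces*, AMS, 1999, Ch. 4.

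[PW] P. Pragacz, A. Weber, Positivity of Schur function expansions of Thom polynomials, *Fund. Math.* 195 (2007).

[R1] R. Rimányi, Thom polynomials, symmetries and incidences of singularities, *Invent. Math.* 143 (2001).

[R2] R. Rimányi, Thom polynomials. A primer, arXiv:2407.13883.
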